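\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Theta functions and the dielectric constant]
{Squares of theta functions, vortex fluctuations and the dielectric
constant of the planar Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The vortices of the planar Villain model form a lattice Coulomb gas.
Following a prediction of Jos\'e, Kadanoff, Kirkpatrick and Nelson, Garban
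and Sep\'ulveda conjectured that the covariance of its potential is
$e^{-\pi^{2}\beta+o(\beta)}$ times that of the free field, and they proved
the lower bound. The upper bound is established here, together with the
precise asymptotic value $2e^{-\pi^{2}\beta}$, uniformly over all large tori
and all test functions. The proof rests on an identity that turns the
variance of a discrete Gaussian into a decoding error. It also gives a
self-contained proof of the Fr\"ohlich--Spencer roughness theorem on the
torus, with the optimal first correction.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

In his study of planar magnets, J.~Villain \cite{villain} replaced the
Boltzmann weight of a pair of neighboring spins by the theta function
\begin{equation}
\sum_{m\in\Z}e^{-\beta(x-2\pi m)^{2}/2}
=\frac{1}{\sqrt{2\pi\beta}}\sum_{n\in\Z}e^{-n^{2}/2\beta}e^{inx}.
\label{jacobi}
\end{equation}
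Each side of \eqref{jacobi} leads to a description of the model. The left one
produces the vortices of Berezinskii \cite{berezinskii} and of Kosterlitz and
Thouless \cite{kt}, and the right one produces a random surface.

To define them, let $\T=(\Z/N\Z)^{2}$. Each edge $e=(e^{-},e^{+})$ is
oriented upward or to the right, $\nabla\phi(e)=\phi(e^{+})-\phi(e^{-})$, and
$-\Delta=\nabla^{*}\nabla$. All inner products and unmarked norms refer to
counting measure. If $f:\T\to\mathbb{R}$ has sum zero, its energy is
\begin{equation}
\En(f)=\ip{f}{Gf},\qquad G=(-\Delta)^{-1}.
\end{equation}
Let $\Lambda$ be the lattice of integer-valued functions on $\T$ with sum
zero. The \textit{Coulomb gas} is the random element $q\in\Lambda$ with
weights
\begin{equation}
\exp\left(-2\pi^{2}\beta\,\En(q)\right).
\label{gas}
\end{equation}
The \textit{integer-valued free field} is the random function $h:\T\to\Z$,
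taken modulo constants, with weights
$\exp\left(-\|\nabla h\|^{2}/2\beta\right)$.

Write $\kappa=4\pi^{2}\beta$. Completing the square and applying Poisson
summation on $\Lambda$ gives the extension of \eqref{jacobi}
\begin{equation}
\E\,e^{\ip{q}{\phi}}=e^{\|\nabla\phi\|^{2}/2\kappa}\;
\E\exp\left(\frac{2\pi i}{\kappa}\ip{\nabla h}{\nabla\phi}\right).
\label{modular}
\end{equation}
As in Banaszczyk \cite{banaszczyk}, this has two consequences. The first one
is
\begin{equation}
\E\,e^{\ip{q}{\phi}}\leq e^{\|\nabla\phi\|^{2}/2\kappa}.
\label{subgauss}
\end{equation}
The second one comes from the quadratic terms in \eqref{modular}: for $g$
with sum zero,
\begin{equation}
\E\ip{h}{g}^{2}=\beta\,\En(g)-4\pi^{2}\beta^{2}\,\E\ip{Gq}{g}^{2}.
\label{duality}
\end{equation}
Thus the fluctuations of the potential $Gq$ measure how far $h$ is from a
real-valued free field. They also determine the dielectric constant of the
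gas.

Fr\"ohlich and Spencer \cite{fs} proved that, for large $\beta$, the last
term in \eqref{duality} is a small fraction of the one before it, however
large the system is. The question considered here is the size of that
fraction. The renormalization group analysis of Jos\'e, Kadanoff, Kirkpatrick
and Nelson \cite{jkkn} predicts
\begin{equation}
\E\ip{Gq}{g}^{2}=e^{-\pi^{2}\beta+o(\beta)}\,\En(g).
\label{conjecture}
\end{equation}
Garban and Sep\'ulveda \cite{gs-vortex} proved a lower bound with this
exponent and conjectured that it gives the true order. The upper bounds in
the literature known to us, such as the one that follows from \cite{bpr},
have the form $e^{-c\beta}$ with an unspecified $c>0$. This paper proves
\eqref{conjecture} and identifies the factor $e^{o(\beta)}$ as $2+o(1)$.

Section \ref{sec-example} contains the identity on which the argument is
based, and tests it on the lattice $\Z$. Section \ref{sec-prediction} recalls
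the origin of the exponent $\pi^{2}$. The results are stated in Section
\ref{sec-statements} and proved in Section \ref{sec-proofs}. Section
\ref{sec-related} compares the method with earlier ones, and Section
\ref{sec-future} lists some questions that remain open.

\section{An identity and a one-dimensional example}
\label{sec-example}

The square of a theta function can be rewritten by passing to the sum and
the difference of the two indices of summation. This classical device is the
basis of the inequalities of Ginibre \cite{ginibre} and of Regev and
Stephens-Davidowitz \cite{rs}. It is used here with one discrete and one
continuous variable.

\begin{theorem}
\label{thm-identity}
Let $\Lambda$ be a lattice of full rank in a Euclidean space. Let
$q\in\Lambda$ have weights $e^{-|q|^{2}/2}$ and let $w$ be an independent
standard Gaussian vector. Then, for every linear functional $\ell$,
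\begin{equation}
\E\,\ell(q)^{2}=\min_{F}\;\E\left(\ell(w)-F(q+w)\right)^{2},
\label{identity}
\end{equation}
where $F$ runs over the measurable $2\Lambda$-periodic functions.
\end{theorem}

\begin{proof}
The vectors $w+q$ and $w-q$ are congruent modulo $2\Lambda$. Write them as
$y+2a$ and $y+2b$, with $y$ in a fundamental domain for $2\Lambda$ and
$a,b\in\Lambda$. The joint density of $(y,a,b)$ is proportional to
\begin{equation*}
e^{-(|q|^{2}+|w|^{2})/2}=e^{-|y+2a|^{2}/4}\,e^{-|y+2b|^{2}/4}.
\end{equation*}
Hence, given $y$, the vectors $a$ and $b$ are independent and have the same
law. Since $q=a-b$ and $w=y+a+b$,
\begin{equation*}
\E\left[\ell(q)^{2}\mid y\right]=2\operatorname{Var}(\ell(a)\mid y)
=\operatorname{Var}(\ell(w)\mid y).
\end{equation*}
Taking expectations gives \eqref{identity}, the minimum being attained at
$F=\E[\ell(w)\mid y]$.
\end{proof}

Therefore any rule that guesses $w$ from the class of $q+w$ modulo
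$2\Lambda$ produces an upper bound for the variance of $q$.

As an example, let $q\in\Z$ have weights $e^{-\kappa q^{2}/2}$, so that $w$
has variance $1/\kappa$. Let $F(y)$ be the representative of $y$ modulo $2$
in $(-1,1]$. The error $w-F(q+w)$ is an integer with the parity of $q$, and
its absolute value is less than $2$ when $|w|<1$. Then \eqref{identity} gives
\begin{equation*}
\E q^{2}\leq\Prob(q\text{ is odd})+\E\left[(|w|+1)^{2}\,;\,|w|\geq1\right]
=2e^{-\kappa/2}\left(1+O(\kappa^{-1/2})\right).
\end{equation*}
Plain rounding thus recovers the leading term of $\E q^{2}$, including its
constant.

\begin{note}
\label{note-odd}
The advantage of \eqref{identity} in high dimension comes from a symmetry. If
$F$ is odd and $2\Lambda$-periodic, then $F(q-w)=-F(q+w)$. So the error is an
odd function of $w$ \textit{for each fixed} $q$. Errors that depend on
independent parts of $w$ are then uncorrelated, whatever the long-range
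correlations of $q$ may be.
\end{note}

\section{A prediction of Jos\'e, Kadanoff, Kirkpatrick and Nelson}
\label{sec-prediction}

The discussion in this section is heuristic, and only its notation is used
later. The nonzero configurations of least energy are the dipoles
$\pm v_{e}$, where
\begin{equation}
v_{e}=\delta_{e^{+}}-\delta_{e^{-}}=\nabla^{*}\one_{e}.
\end{equation}
The effective resistance across an edge of $\Z^{2}$ is $\tfrac12$, so in a
large torus the weight \eqref{gas} of a dipole is close to
\begin{equation}
\varepsilon=e^{-\kappa/4}=e^{-\pi^{2}\beta}.
\end{equation}
If the gas consisted of independent dipoles, the variance of $\ip{q}{\phi}$
would be about $2\varepsilon\|\nabla\phi\|^{2}$. The choice $\phi=Gg$ leads
to \eqref{conjecture}.

There are two obstacles to this reasoning. The interaction between dipoles
decays like the inverse square of the distance, and is not absolutely
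summable. In addition, a positive density of unpaired charges, no matter how
small, would dominate the variance for slowly varying $\phi$. The first
obstacle is removed by Note \ref{note-odd}. The second one is removed by a
decoding rule that works on all scales.

\section{The dielectric constant. Statements of the results}
\label{sec-statements}

The letters $C$ and $c$ denote positive absolute constants, which may change
from line to line. All the statements below assume $\beta\geq\beta_{0}$, for
a sufficiently large absolute constant $\beta_{0}$, and $N\geq\beta^{7}$.

\begin{theorem}
\label{thm-upper}
For every $\phi:\T\to\mathbb{R}$,
\begin{equation}
\E\ip{q}{\phi}^{2}\leq
2e^{-\pi^{2}\beta}\left(1+\frac{C}{\sqrt{\beta}}\right)\|\nabla\phi\|^{2}.
\label{upper}
\end{equation}
\end{theorem}

\begin{theorem}
\label{thm-lower}
For every $\phi:\T\to\mathbb{R}$,
\begin{equation}
\E\ip{q}{\phi}^{2}\geq
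2e^{-\pi^{2}\beta}\left(1-\frac{C\log\beta}{\sqrt{\beta}}\right)
\|\nabla\phi\|^{2}.
\label{lower}
\end{equation}
\end{theorem}

With $\phi=Gg$, these give a sharp form of \eqref{conjecture}. The
corresponding statement for the surface is given next.

\begin{corollary}
\label{cor-height}
For every $g:\T\to\mathbb{R}$ with sum zero,
\begin{equation}
\E\ip{h}{g}^{2}=\left[\beta-8\pi^{2}\beta^{2}e^{-\pi^{2}\beta}
\left(1+O\left(\frac{\log\beta}{\sqrt{\beta}}\right)\right)\right]\En(g),
\label{height}
\end{equation}
with an absolute implied constant. Moreover,
\begin{equation}
\E\,e^{\ip{h}{g}}\geq\exp\left(\frac12\left[\beta-8\pi^{2}\beta^{2}
e^{-\pi^{2}\beta}\left(1+\frac{C}{\sqrt{\beta}}\right)\right]\En(g)\right).
\label{laplace}
\end{equation}
\end{corollary}

\begin{note}
The choice $g=\delta_{x}-\delta_{y}$ shows that the variance of $h(x)-h(y)$
grows like the logarithm of the distance. The bound \eqref{laplace} is the
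inequality of Fr\"ohlich and Spencer, and \eqref{height} shows that its
constant $8\pi^{2}$ cannot be lowered.

Bauerschmidt, Park and Rodriguez \cite{bpr} proved that, for large $\beta$
and along a geometric sequence of tori, $h$ converges to a Gaussian free
field. Write its covariance as $\beta_{\rm eff}(-\Delta)^{-1}$. The
convergence holds for Laplace transforms, hence for variances, and
\eqref{height} evaluates the dielectric constant:
\begin{equation}
\frac{\beta}{\beta_{\rm eff}}
=1+\left(8\pi^{2}+o(1)\right)\beta e^{-\pi^{2}\beta},
\qquad\beta\to\infty.
\end{equation}
\end{note}

The upper bound carries over to free boundary conditions.

\begin{corollary}
\label{cor-free}
Let $\Omega$ be a finite connected subgraph of $\Z^{2}$, and let $q$ be the
neutral Coulomb gas \eqref{gas} defined with the graph Laplacian of $\Omega$.
Then \eqref{upper} holds for every finitely supported $\phi$ on $\Z^{2}$, the
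gradient being taken in $\Z^{2}$.
\end{corollary}

\section{Proofs}
\label{sec-proofs}

Distances in $\T$ are measured in the supremum norm, and an edge $e$ is
located at $e^{-}$. The closed ball is denoted by $B(x,r)$. A set is
\textit{$r$-separated} if its elements are at mutual distances greater than
$r$. The \textit{$r$-classes} of a set are its connected components when
points at distance at most $r$ are joined. Put
\begin{equation}
R=\lceil\beta\rceil,\qquad\delta=e^{-0.26\kappa},\qquad
r_{0}=R^{6},\qquad r_{j+1}=r_{j}^{100}.
\end{equation}
Observe that $\delta/\varepsilon$ is exponentially small in $\beta$. The set
of points within distance $R$ of $A$ is written $A^{R}$, and $e^{R}$ stands
for $\{e^{-},e^{+}\}^{R}$.

Let $\eta(e)$ be independent centered Gaussian variables of variance
$1/\kappa$, independent of $q$, and set $w=\nabla^{*}\eta$. The density of
$w$ on the functions with sum zero is proportional to $e^{-\kappa\En(w)/2}$,
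so Theorem \ref{thm-identity} applies to the pair $(q,w)$.

A random field on vertices or edges is called \textit{$r$-local} if, for each
fixed $q$, its value at any location is an \textit{odd} function of the
variables $\eta(e)$ within distance $r$ of that location. Given $q$, its
values on a $2r$-separated set are independent and symmetric. A family of
events $(E_{x})$, indexed by vertices or edges, is \textit{$(r,p)$-sparse} if
\begin{equation*}
\Prob\Big(\bigcap_{x\in X}E_{x}\Big)\leq p^{|X|}
\quad\text{for every $r$-separated set }X.
\end{equation*}
A field is called $(r,p)$-sparse if the events on which its values are
nonzero form such a family. Events of probability zero are ignored.

\subsection{Auxiliary results}

For $s\geq3$ and $Z\subset\T$, let $\chi_{Z}^{s}(y)$ be equal to $1$ if
$t=\operatorname{dist}(y,Z)\leq s$, to $2-\log t/\log s$ if
$s\leq t\leq s^{2}$, and to $0$ if $t\geq s^{2}$. Since
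$\chi_{Z}^{s}=\max_{z\in Z}\chi_{\{z\}}^{s}$, summation over concentric
squares gives
\begin{equation}
\|\nabla\chi_{Z}^{s}\|^{2}\leq\frac{C|Z|}{\log s},\qquad
\operatorname{Lip}(\chi_{Z}^{s})\leq\frac{1}{s\log s}.
\label{cutoff}
\end{equation}

For $D\subsetneq\T$, let $G_{D}u$ be the function supported in $D$ that
satisfies $-\Delta G_{D}u=u$ on $D$. Define
\begin{equation}
\En_{D}(u)=\ip{u}{G_{D}u}
=\max_{\supp\phi\subset D}\left(2\ip{u}{\phi}-\|\nabla\phi\|^{2}\right).
\label{variational}
\end{equation}
This depends only on the restriction of $u$ to $D$. The first lemma shows
that the dipoles are separated from all other configurations by a gap in
energy.

\begin{lemma}
\label{lem-energy}
Let $u\neq0$ be integer-valued and assume
$(\supp u)^{R}\subset D\subsetneq\T$.
\begin{enumerate}
\item[(a)] If $u=\pm v_{e}$, there is an edge function $j_{e}$, supported
within distance $2R$ of $e$, with $\nabla^{*}j_{e}=v_{e}$ and
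\begin{equation*}
\tfrac12-CR^{-2}\leq\En_{D}(u)\leq\En(u)\leq\|j_{e}\|^{2}\leq\tfrac12+CR^{-2}.
\end{equation*}
\item[(b)] If $|\supp u|\leq2$ and $\sum u\neq0$, then $\En_{D}(u)\geq2$.
\item[(c)] If $u$ is not of the form $\pm v_{e}$, then
$\En_{D}(u)\geq\tfrac{13}{24}>0.54$.
\end{enumerate}
\end{lemma}

\begin{proof}
The potential kernel $a$ of $\Z^{2}$ satisfies $\Delta a=4\delta_{0}$,
vanishes at the origin, equals $1$ at its neighbors, and has the expansion
$a(x)=\frac{2}{\pi}\log|x|_{2}+\text{const}+O(|x|^{-2})$; see
\cite[Section 4.4]{ll}. Hence
$\varphi(x)=\frac14\left(a(x-e^{-})-a(x-e^{+})\right)$ solves
$-\Delta\varphi=v_{e}$ and has $\|\nabla\varphi\|^{2}=\frac12$. At distance
$t$ from $e$, one has $\varphi=O(t^{-1})$ and $\nabla\varphi=O(t^{-2})$.
Multiply $\varphi$ by a cutoff that decreases linearly from $1$ to $0$ between
the distances $R/2$ and $R$. The product $\phi$ satisfies
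\begin{equation}
2\ip{v_{e}}{\phi}-\|\nabla\phi\|^{2}
=\tfrac12-\|\nabla(\varphi-\phi)\|^{2}\geq\tfrac12-CR^{-2}.
\label{dipole}
\end{equation}
This is the first inequality in (a). Now take the same function on the dual
lattice, for the edge dual to $e$. Its rotated gradient $\nabla^{\perp}\phi$
is annihilated by $\nabla^{*}$. For the appropriate orientation,
$j_{e}=\one_{e}-\nabla^{\perp}\phi$ has squared norm equal to $1$ minus the
left-hand side of \eqref{dipole}. This is the last inequality in (a). The two
in the middle follow from \eqref{variational} and Thomson's principle.

To prove (b), insert a multiple of $\chi_{\supp u}^{\sqrt{R}}$ in
\eqref{variational}. This gives $\En_{D}(u)\geq c\log R$.

For (c), if $|u(x)|\geq2$, the choice $\phi=\pm\frac12\delta_{x}$ gives
$\En_{D}(u)\geq1$. If $\supp u$ contains three points, let $\psi$ be the sign
of $u$ at these points and $0$ elsewhere. They span at most two edges, so
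$\|\nabla\psi\|^{2}\leq16$, and $\phi=\frac{3}{16}\psi$ gives
$\En_{D}(u)\geq\frac{9}{16}$. In view of (b), the only case left is
$u=\delta_{x}-\delta_{y}$ with $x$ and $y$ not adjacent. Each of $x,y$ has two
neighbors that are not adjacent to the other one. Let $\psi$ be $1$ at two
such neighbors of $x$, $-1$ at two such neighbors of $y$, and $0$ elsewhere.
Then $\|\nabla\psi\|^{2}\leq24$ and $\ip{u+\frac14\Delta u}{\psi}=1$. The
choice $\phi=\frac14u+\frac{1}{24}\psi$ gives
$\En_{D}(u)\geq\frac12+\frac{1}{24}$.
\end{proof}

The next lemma makes Note \ref{note-odd} quantitative.

\begin{lemma}
\label{lem-mgf}
Let $P$ be an $r$-local and $(r,p)$-sparse edge field with $|P|\leq r$, where
$r$ is a positive integer. If $\|f\|_{\infty}\leq1/(50r^{3})$, then
\begin{equation}
\E\,e^{\ip{P}{f}}\leq\exp\left(50r^{4}p\,\|f\|^{2}\right).
\label{mgf}
\end{equation}
In particular, $\E\ip{P}{f}^{2}\leq100r^{4}p\,\|f\|^{2}$ for every $f$.
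\end{lemma}

\begin{proof}
Split the edges into $n=50r^{2}$ sets, each one $2r$-separated. Let $X$ be one
of them. Conditioning on $q$ and using $\cosh t\leq1+t^{2}$ for $|t|\leq1$
gives
\begin{align*}
\E\prod_{e\in X}e^{nP(e)f(e)}&=\E\prod_{e\in X}\cosh\left(nP(e)f(e)\right)\\
&\leq\E\prod_{e\in X}\left(1+n^{2}r^{2}f(e)^{2}\one_{P(e)\neq0}\right)
\leq\prod_{e\in X}\left(1+pn^{2}r^{2}f(e)^{2}\right).
\end{align*}
The last step follows by expanding the product. H\"older's inequality now
yields \eqref{mgf}. Replacing $f$ by $tf$ and letting $t\to0$ yields the
second claim.
\end{proof}

\subsection{Decoding at the smallest scale}

Let $z(x)\in(-1,1)$ be the representative of $q(x)+w(x)$ modulo $2$, and let
$S=\{x:|z(x)|>\frac12\}$. For each $3R$-class $\Gamma$ of $S$ with
$|\Gamma|\leq34$, let $m_{\Gamma}$ minimize
\begin{equation}
\En_{\Gamma^{R}}(z+2m)
\label{decoder}
\end{equation}
among the functions $m$ supported in $\Gamma$ with values in $\{0,\pm1\}$.
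The minimizer is unique almost surely. Define
\begin{equation*}
\widehat{w}_{0}=z+2\sum_{\Gamma}m_{\Gamma},\qquad d=w-\widehat{w}_{0}.
\end{equation*}
The error $d$ is integer-valued. Put $P_{0}(e)=a$ if
$d(e^{+})=-d(e^{-})=a\in\{\pm1,\pm2\}$, and $P_{0}(e)=0$ otherwise. Finally,
let
\begin{equation*}
\rho_{0}=d-\nabla^{*}P_{0}.
\end{equation*}
Changing the sign of $\eta$ changes the sign of $z$. It follows that
$\widehat{w}_{0}$, $P_{0}$ and $\rho_{0}$ are $R^{2}$-local.

\begin{proposition}
\label{prop-first}
The field $\rho_{0}$ is $(r_{0},\delta r_{0}^{-1400})$-sparse, the field
$P_{0}$ is $(r_{0},4e^{-\kappa/32})$-sparse, and for every edge function $f$,
\begin{equation}
\E\ip{P_{0}}{f}^{2}\leq2\varepsilon\left(1+C\beta^{-1/2}\right)\|f\|^{2}.
\label{main-term}
\end{equation}
\end{proposition}

\begin{proof}
For deterministic $\phi$ and $\psi$, define
\begin{equation*}
J(\phi,\psi)=2\ip{q}{\phi}-\|\nabla\phi\|^{2}+2\ip{w}{\psi}-\|\nabla\psi\|^{2}.
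\end{equation*}
The bound \eqref{subgauss} gives $\E e^{\kappa J/2}\leq1$, and so
\begin{equation}
\Prob(J(\phi,\psi)\geq t)\leq e^{-\kappa t/2}.
\label{chernoff}
\end{equation}
Moreover, $J$ is additive over pairs whose supports are at distance at least
$2$ from each other.

Let $T=\{y:q(y)\neq0\text{ or }|w(y)|\geq\frac12\}$. Then $S\subset T$, and
$d$ vanishes outside $T$. If $y\in T$, one of the four numbers
$J(\pm\frac18\delta_{y},0)$, $J(0,\pm\frac18\delta_{y})$ is at least
$\frac{1}{16}$. Additivity and \eqref{chernoff} give the sparseness of
$P_{0}$.

Let $\mathcal{F}_{x}$ be the set of functions
$\frac{1}{16}(G_{A^{R}}u_{1}+u_{2})$, where $A\subset B(x,R^{5})$ has at most
$34$ points, and $u_{1},u_{2}$ are integer-valued, supported in $A$ and
bounded by $32$. Then $|\mathcal{F}_{x}|\leq\beta^{C}$. Let $\mathcal{B}_{x}$
be the event that $J(\phi,\psi)\geq0.54$ for some
$\phi,\psi\in\mathcal{F}_{x}$. Additivity and \eqref{chernoff} show that these
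events are $(r_{0},p)$-sparse with
\begin{equation}
p=\beta^{C}e^{-0.27\kappa}\leq\delta r_{0}^{-1400}.
\label{bad}
\end{equation}

It is shown next that, outside $\mathcal{B}_{x}$, one of the following holds:
\begin{enumerate}
\item[(A)] $d=0$ on $B(x,R^{3})$;
\item[(B)] for some $e$, $d=\pm v_{e}$ on $B(x,R^{3})$, and $q$ agrees on
$e^{R}$ with $v_{e}$ or with $-v_{e}$;
\item[(C)] for some $e$, $d=\pm2v_{e}$ on $B(x,R^{3})$, and
$|\ip{w}{G_{e^{R}}v_{e}}|\geq\En_{e^{R}}(v_{e})$.
\end{enumerate}

Assume that $\mathcal{B}_{x}$ does not occur. Then $|q|<\frac32$ and
$|w|<\frac32$ on $B(x,R^{5})$, since otherwise a function
$\pm\frac38\delta_{y}$ would give $J\geq\frac{9}{16}$. Also, each of $|q|$ and
$|w|$ is at least $\frac12$ at no more than $17$ points of this ball.
Otherwise a function $\frac{1}{16}\sum\pm\delta_{y}$ with $18$ terms would
give $J\geq\frac{18}{16}-\frac{8\cdot18}{256}=\frac{9}{16}$. Hence
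$|T\cap B(x,R^{5})|\leq34$, and there is $t\in[R^{3},R^{4}]$ such that $T$
does not meet $B(x,t+R^{2})\setminus B(x,t)$. Every $3R$-class of $S$ that
meets $B(x,t)$ is contained in this ball and has at most $34$ points. Let $u$
be the restriction of $q$ to $B(x,t)$.

\smallskip
\noindent\textit{Case 1: $u\neq0$.} Let $D=(\supp u)^{R}$. Then
$J(G_{D}u,0)=\En_{D}(u)$, so Lemma \ref{lem-energy}(c) forces $u=\pm v_{e}$.
A point $y\in B(x,R^{5})$ with $|w(y)|\geq\frac12$ would give
\begin{equation*}
J(G_{D}u,\pm\tfrac18\delta_{y})\geq\En_{D}(v_{e})+\tfrac{1}{16}>0.54,
\end{equation*}
so there is no such point. Therefore $S$ and $T$ both meet $B(x,t)$ exactly in
$\{e^{-},e^{+}\}$. On $D$, the competitors in \eqref{decoder} have the form
$w+u'$, where $u'$ is supported in $\{e^{-},e^{+}\}$ and takes values in
$\{\pm1,\pm3\}$ there. Both $u'=v_{e}$ and $u'=-v_{e}$ occur. Averaging over
these two shows that the minimizer satisfies
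$\En_{D}(w+u')\leq\En_{D}(w)+\En_{D}(v_{e})$, that is,
\begin{equation*}
-2\ip{w}{G_{D}u'}\geq\En_{D}(u')-\En_{D}(v_{e}).
\end{equation*}
If $u'\neq\pm v_{e}$, then either $u'=\pm3v_{e}$ or $\sum u'\neq0$. In both
cases $\En_{D}(u')\geq2$, and
\begin{equation*}
J(G_{D}u,-\tfrac14G_{D}u')\geq\tfrac34\En_{D}(v_{e})+\tfrac{3}{16}\En_{D}(u')
>0.54.
\end{equation*}
This is excluded, so (B) holds.

\smallskip
\noindent\textit{Case 2: $u=0$.} In $B(x,t+R^{2})$ one has $q=0$ and
$|w|<\frac32$. A point of this ball with $z\neq w$ has $1<|w|<\frac32$, and
therefore belongs to $S$. So, for each class $\Gamma\subset B(x,t)$, one of
the competitors in \eqref{decoder} agrees with $w$ on $\Gamma^{R}$. Write the
restriction of $d$ to $\Gamma$ as $2u_{\Gamma}$. Then $u_{\Gamma}$ is
integer-valued and bounded by $2$, and minimality gives
$\ip{w}{G_{\Gamma^{R}}u_{\Gamma}}\geq\En_{\Gamma^{R}}(u_{\Gamma})$. Let
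$A=S\cap B(x,t)$, $D=A^{R}$ and $u'=\sum u_{\Gamma}$, so that $d=2u'$ on
$B(x,t)$. The sets $\Gamma^{R}$ are at mutual distances greater than $R$, and
summation yields
\begin{equation}
\ip{w}{G_{D}u'}\geq\En_{D}(u').
\label{ml}
\end{equation}
Thus $J(0,G_{D}u')\geq\En_{D}(u')$, and Lemma \ref{lem-energy}(c) shows that
$u'=0$ or $u'=\pm v_{e}$. The first possibility is (A). In the second one,
suppose that $A$ has a point $y$ different from $e^{-}$ and $e^{+}$. Then
$|w(y)|\geq\frac12$ and $\ip{\nabla G_{D}u'}{\nabla\delta_{y}}=u'(y)=0$, so
that
\begin{equation*}
J(0,G_{D}u'\pm\tfrac18\delta_{y})\geq\En_{D}(v_{e})+\tfrac{1}{16}>0.54
\end{equation*}
for one choice of sign. Hence $A=\{e^{-},e^{+}\}$, and \eqref{ml} gives (C).

\smallskip
Each of (A), (B), (C) implies $\rho_{0}(x)=0$. The sparseness of $\rho_{0}$
now follows from \eqref{bad}.

It remains to prove \eqref{main-term}. Let $b=\En_{e^{R}}(v_{e})$. By
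\eqref{chernoff}, the condition on $q$ in (B) has probability at most
$2e^{-\kappa b/2}$. The variable $\ip{w}{G_{e^{R}}v_{e}}$ is Gaussian with
variance $b/\kappa$, so the condition on $w$ in (C) has probability at most
$C\kappa^{-1/2}e^{-\kappa b/2}$. Lemma \ref{lem-energy}(a) gives
$e^{-\kappa b/2}\leq\varepsilon(1+C/\beta)$. Therefore
\begin{equation*}
\E P_{0}(e)^{2}\leq2\varepsilon\left(1+C\beta^{-1/2}\right)+4\delta.
\end{equation*}
If $e'\neq e$ is within distance $2R^{2}$ of $e$, then $P_{0}(e)P_{0}(e')$
vanishes outside $\mathcal{B}_{e^{-}}$, and its expectation is at most
$4\delta$ in absolute value. For all other $e'$ the expectation is zero, by
locality. Since $R^{4}\delta\leq\varepsilon/\beta$, this gives
\eqref{main-term}.
\end{proof}

\subsection{Decoding at all scales}

The residual error $\rho_{0}$ is rare, but it need not be neutral. It is now
removed one scale at a time.

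\begin{proposition}
\label{prop-scales}
For each $j\geq1$ there are $r_{j}$-local fields $\widehat{w}_{j}$, $P_{j}$
and $\rho_{j}$ such that:
\begin{enumerate}
\item[(i)] $\widehat{w}_{j}$ is a function of $z$, the field $\rho_{j}$ is
integer-valued, and
\begin{equation*}
w-\widehat{w}_{j}=\nabla^{*}(P_{0}+\cdots+P_{j})+\rho_{j};
\end{equation*}
\item[(ii)] $|P_{j}|\leq r_{j}$ and $|\rho_{j}|\leq|w|+r_{j}$;
\item[(iii)] $\rho_{j}$ is $(r_{j},\delta r_{j}^{-1400})$-sparse;
\item[(iv)] $P_{j}$ is $(r_{j},\delta r_{j}^{-10})$-sparse.
\end{enumerate}
\end{proposition}

\begin{proof}
Properties (i)--(iii) hold for $j=0$, by the construction above and
Proposition \ref{prop-first}. Assume that the fields have been constructed up
to the index $j$. Write $r=r_{j}$, $k=400$ and
$\xi=\eta-P_{0}-\cdots-P_{j}$, so that
\begin{equation}
\ip{\widehat{w}_{j}}{\chi}=\ip{\xi}{\nabla\chi}-\ip{\rho_{j}}{\chi}
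\label{reading}
\end{equation}
for every function $\chi$. Fix orderings of the points and of the subsets of
$\T$, and a shortest path between each pair of points. The argument does not
require $r$ to be smaller than $N$.

\smallskip
\noindent\textit{Step 1: the construction.} A point $y$ is \textit{marked} if
it belongs to a set $Z$ with
\begin{equation*}
|Z|\leq k,\qquad\operatorname{diam}Z\leq r^{11},\qquad
|\ip{\widehat{w}_{j}}{\chi_{Z}^{r^{5}}}|\geq\tfrac12.
\end{equation*}
An $r^{31}$-class $\Gamma$ of marked points is \textit{small} if it has a
subset $Z$, with $|Z|\leq k$, such that every point of $\Gamma$ is within
distance $r^{12}$ of $Z$. In that case
$\operatorname{diam}\Gamma\leq2kr^{31}$. Let $Z_{\Gamma}$ be the first such
subset and $y_{\Gamma}$ its first point. Define $\gamma(y_{\Gamma})$ to be the
integer nearest to
$\ip{\widehat{w}_{j}}{\chi_{Z_{\Gamma}}^{r^{15}}}$, with ties resolved toward
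zero, provided that its absolute value is at most $r^{4}$. Put $\gamma=0$ in
all other cases, and set
\begin{equation*}
\widehat{w}_{j+1}=\widehat{w}_{j}-\gamma,\qquad\sigma=\rho_{j}+\gamma.
\end{equation*}

An $r^{32}$-class $K$ of $\supp\sigma$ is \textit{removable} if
\begin{equation*}
\sum_{K}\sigma=0,\qquad\sum_{K}|\sigma|\leq r^{5},\qquad
\operatorname{diam}K\leq r^{33},\qquad
\operatorname{dist}(K,\supp\rho_{j})\leq r^{33}.
\end{equation*}
Transporting the charges of such a class to its first point, along the fixed
paths, writes $\sigma\one_{K}$ as $\nabla^{*}$ of an edge function. Let
$P_{j+1}$ be the sum of these edge functions. Then
$\rho_{j+1}=\sigma-\nabla^{*}P_{j+1}$ is the restriction of $\sigma$ to the
classes that are not removable.

The value of each new field at a given location depends on $\widehat{w}_{j}$
and $\rho_{j}$ only within distance $r^{35}$, and it changes sign with them.
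So the new fields are $r_{j+1}$-local. A ball of radius $r^{35}$ has at most
$r^{71}$ points, whence $|P_{j+1}|\leq r^{76}$. Properties (i) and (ii) follow.
If $P_{j+1}(e)\neq0$, then $\supp\rho_{j}$ meets $B(e^{-},r^{35})$. Thus
$P_{j+1}$ is $(r_{j+1},\delta r^{-1329})$-sparse, and (iv) holds. The next two
steps establish (iii).

\smallskip
\noindent\textit{Step 2: a sufficient condition for $\rho_{j+1}(x)=0$.} Let
$B=B(x,r^{35})$, and assume that
\begin{enumerate}
\item[(H1)] $B\cap\supp\rho_{j}$ has no $r$-separated subset with $k$ points;
\item[(H2)] $|w|\leq r$ on $B$;
\item[(H3)] $|\ip{\xi}{\nabla\chi_{Z}^{s}}|<\frac14$ for all $Z\subset B$ with
$|Z|\leq k$, and $s\in\{r^{5},r^{15}\}$.
\end{enumerate}
By (H1), the set $B\cap\supp\rho_{j}$ is covered by fewer than $k$ balls of
radius $r$. So there is $t\in[r^{34},r^{35}-3r^{34}]$ such that $\rho_{j}$
vanishes on $B(x,t+3r^{34})\setminus B(x,t)$. Let $\rho$ be the restriction of
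$\rho_{j}$ to $B(x,t)$, and let $Y$ be a maximal $r$-separated subset of its
support. Then $|Y|<k$, and (ii) and (H2) give $\sum|\rho|\leq18kr^{3}$.

The $3r^{10}$-classes of $Y$ are called \textit{groups}. A group $U$ has
diameter at most $r^{11}$. Let $\rho_{U}$ be the part of $\rho$ within
distance $r$ of $U$, and let $Q_{U}=\sum\rho_{U}$ be its charge. The function
$\chi_{U}^{r^{5}}$ equals $1$ on $\supp\rho_{U}$ and vanishes on the rest of
$\supp\rho_{j}$. By \eqref{reading} and (H3), all the points of a group with
$Q_{U}\neq0$ are marked.

In the other direction, \eqref{reading} and (H3) show that a marked point of
$B'=B(x,t+2r^{34})$ is within distance $2r^{11}$ of $Y$. Hence every class
$\Gamma$ of marked points that meets $B'$ is contained in $B'$ and is small.
For such a class, consider $\chi=\chi_{Z_{\Gamma}}^{r^{15}}$. A group with
$Q_{U}\neq0$ is either contained in $\Gamma$, and then $\chi=1$ on
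$\supp\rho_{U}$, or it is at distance greater than $r^{31}$ from $\Gamma$, and
then $\chi=0$ there. By \eqref{cutoff}, the groups with $Q_{U}=0$ contribute
to $\ip{\rho}{\chi}$ a total of at most
\begin{equation*}
18kr^{3}\cdot2r^{11}\cdot r^{-15}<\tfrac14
\end{equation*}
in absolute value. Another use of \eqref{reading} and (H3) gives
\begin{equation*}
\gamma(y_{\Gamma})=-\sum_{U\subset\Gamma}Q_{U}.
\end{equation*}

For each $\Gamma$, add together the charge $\gamma(y_{\Gamma})$, the functions
$\rho_{U}$ with $U\subset\Gamma$ and $Q_{U}\neq0$, and the function $\rho_{U}$
with $Q_{U}=0$ whose support contains $y_{\Gamma}$, if there is one. These
sums, along with the remaining $\rho_{U}$, decompose $\sigma\one_{B'}$ into
neutral pieces with disjoint supports, each of diameter at most $r^{32}$.
Their supports lie within distance $2r^{11}$ of $Y$. It follows that every
$r^{32}$-class of $\supp\sigma$ that meets $B'$ is a union of supports of such
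pieces, and has diameter at most $2kr^{32}$. The sum of $|\sigma|$ over it is
at most $36kr^{3}$. All these classes are removable, and therefore
$\rho_{j+1}(x)=0$.

\smallskip
\noindent\textit{Step 3: the probability of failure.} Let
$p=\delta^{3}r^{-500000}$. It is claimed that the failures of each one of
(H1), (H2), (H3), indexed by $x$, form an $(r_{j+1},p)$-sparse family.

For (H1), the induction hypothesis gives the sparseness constant
$(r^{71}\delta r^{-1400})^{400}\leq p$. For (H2), the values of $w$ in distant
balls are independent and have variance $4/\kappa$. This gives the constant
$2r^{71}e^{-\kappa r^{2}/8}\leq p$.

For (H3), apply H\"older's inequality with exponent $2$ for $\eta$ and
$2^{i+2}$ for $P_{i}$. Lemma \ref{lem-mgf}, Proposition \ref{prop-first} and
(iv) show that, if $\|f\|_{\infty}\leq r^{-4}$, then
\begin{equation}
\log\E\,e^{\ip{\xi}{f}}\leq\Big(\frac{1}{\kappa}+800r_{0}^{4}e^{-\kappa/32}
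+200\,\delta\sum_{i\geq1}2^{i}r_{i}^{-6}\Big)\|f\|^{2}
\leq\frac{2}{\kappa}\|f\|^{2}.
\label{noise}
\end{equation}
Let $X$ be $r_{j+1}$-separated. For each $x\in X$ fix a set $Z_{x}$ and a
number $s_{x}$ as in (H3), and also a sign. Take
$f=\lambda\sum_{x\in X}\pm\nabla\chi_{Z_{x}}^{s_{x}}$ with
$\lambda=c_{1}\kappa\log r$, where $c_{1}$ is a small absolute constant. The
terms have disjoint supports, so \eqref{cutoff} gives
$\|f\|_{\infty}\leq\kappa r^{-5}\leq r^{-4}$ and
$\|f\|^{2}\leq C\lambda^{2}|X|/\log r$. By \eqref{noise}, the probability that
$\pm\ip{\xi}{\nabla\chi_{Z_{x}}^{s_{x}}}\geq\frac14$ for all $x\in X$ is at
most
\begin{equation*}
\exp\left(-\frac{\lambda|X|}{4}+\frac{2C\lambda^{2}|X|}{\kappa\log r}\right)
\leq r^{-c\kappa|X|}.
\end{equation*}
There are at most $r^{C}$ choices for each $x$. Since $r\geq\beta$, the
resulting constant $r^{C-c\kappa}$ is less than $p$ when $\beta$ is large.
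This proves the claim.

Now let $X$ be nonempty and $r_{j+1}$-separated. If $\rho_{j+1}\neq0$ at every
point of $X$, Step 2 shows that one of the three hypotheses fails on at least
a third of $X$. This has probability at most
\begin{equation*}
3\cdot2^{|X|}p^{|X|/3}\leq\left(6p^{1/3}\right)^{|X|}
\leq\left(\delta r_{j+1}^{-1400}\right)^{|X|},
\end{equation*}
which is (iii).
\end{proof}

\subsection{The main results}
\mbox{}

\smallskip
\noindent
\textit{\textbf{Proof of Theorem \ref{thm-upper}}}. The variable
$\ip{\widehat{w}_{j}}{\phi}$ is a $2\Lambda$-periodic function of $q+w$.
Theorem \ref{thm-identity} and Proposition \ref{prop-scales}(i) give
\begin{equation*}
\left(\E\ip{q}{\phi}^{2}\right)^{1/2}\leq
\sum_{i=0}^{j}\left(\E\ip{P_{i}}{\nabla\phi}^{2}\right)^{1/2}
+\left(\E\ip{\rho_{j}}{\phi}^{2}\right)^{1/2}.
\end{equation*}
By (ii), (iii) and the Cauchy--Schwarz inequality,
$\E\rho_{j}(x)^{2}\leq Cr_{j}^{-698}$. The torus is finite, so the last term
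tends to $0$ as $j\to\infty$. The term $i=0$ is bounded by \eqref{main-term},
and the others by Lemma \ref{lem-mgf} and (iv). The outcome is
\begin{equation*}
\left(\E\ip{q}{\phi}^{2}\right)^{1/2}\leq
\Big(\sqrt{2\varepsilon(1+C\beta^{-1/2})}+10\sqrt{\delta}
\sum_{i\geq1}r_{i}^{-3}\Big)\|\nabla\phi\|.
\end{equation*}
Since $\delta=\varepsilon e^{-0.01\kappa}$, this is \eqref{upper}. \qed

\medskip
\noindent
\textit{\textbf{Proof of Theorem \ref{thm-lower}}}. Let
$\Phi=\ip{w}{\phi}-F(q+w)$ be the error of the optimal rule in
\eqref{identity}, so that $\E\ip{q}{\phi}^{2}=\E\Phi^{2}$. A lower bound is
obtained, in the manner of Chapman and Robbins \cite{cr}, from moves that do
not change $q+w$ modulo $2\Lambda$.

For an edge $e$ and $a\in\{0,\pm1\}$, let $A_{e,a}$ be the event that
$q'=q-av_{e}$ vanishes on $B(e^{-},5R)$ and satisfies
$|\ip{q'}{Gv_{e}}|\leq1/\kappa$. Theorem \ref{thm-upper} and Chebyshev's
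inequality give $\Prob(A_{e,0})\geq1-C\beta^{2}\varepsilon$. For $a=\pm1$, a
shift of the summation variable and the symmetry $q\to-q$ give
\begin{equation}
\Prob(A_{e,a})=e^{-\kappa\En(v_{e})/2}\,
\E\left[\cosh\left(\kappa\ip{q}{Gv_{e}}\right);A_{e,0}\right]
\geq\varepsilon(1-C/\beta).
\label{isolated}
\end{equation}

Choose the flows $j_{e}$ of Lemma \ref{lem-energy}(a) to be images of one
another under symmetries of the torus. For $a,s\in\{\pm1\}$, define
\begin{align*}
E_{e,a,s}&=A_{e,a}\cap\left\{\kappa s\ip{\eta}{j_{e}}\geq4\log\beta\right\},\\
\tau_{e,a,s}(q,\eta)&=(q-av_{e},\,\eta-sj_{e}).
\end{align*}
The four events attached to $e$ are disjoint. Their total probability $\mu$
does not depend on $e$. The variance of $\kappa\ip{\eta}{j_{e}}$ is of order
$\beta$, so \eqref{isolated} yields
\begin{equation}
\mu\geq2\varepsilon\left(1-C\beta^{-1/2}\log\beta\right).
\label{mu}
\end{equation}

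The map $\tau=\tau_{e,a,s}$ changes $q+w$ by $-(a+s)v_{e}\in2\Lambda$. Hence
\begin{equation}
\Phi-\Phi\circ\tau=s\nabla\phi(e).
\label{jump}
\end{equation}
Let $\omega$ be the joint density of $(q,\eta)$, and let
$L_{e,a,s}=\omega/(\omega\circ\tau)$. On $E_{e,a,s}$, Lemma
\ref{lem-energy}(a) gives
\begin{equation*}
-\log L_{e,a,s}=\kappa a\ip{q'}{Gv_{e}}+\kappa s\ip{\eta}{j_{e}}
+\tfrac{\kappa}{2}\left(\En(v_{e})-\|j_{e}\|^{2}\right)\geq4\log\beta-2.
\end{equation*}
Introduce the edge fields
\begin{equation*}
X(e)=\sum_{a,s}s\,\one_{E_{e,a,s}},\qquad
X'(e)=\sum_{a,s}s\left(\one_{E_{e,a,s}}L_{e,a,s}\right)\circ\tau_{e,a,s}^{-1}.
\end{equation*}
For any square-integrable $\Psi$, a change of variables shows, with the
indices suppressed, that
\begin{equation}
\E\left[\Psi\cdot(\one_{E}L)\circ\tau^{-1}\right]
=\E\left[\one_{E}\cdot\Psi\circ\tau\right].
\label{change}
\end{equation}
Let $f=\nabla\phi$. Then \eqref{jump} and \eqref{change} give
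\begin{equation}
\E\left[\Phi\,\ip{X-X'}{f}\right]=\mu\|f\|^{2}.
\label{correlation}
\end{equation}

For fixed $q$, both $X(e)$ and $X'(e)$ are odd functions of
$\ip{\eta}{j_{e}}$. So the two fields are $2R$-local, and the values of either
one at distance greater than $4R$ are orthogonal. If $e\neq e'$ are within
distance $4R$, the events $A_{e,\pm1}$ and $A_{e',\pm1}$ are disjoint, and
$X(e)X(e')=0$. Therefore $\E\ip{X}{f}^{2}=\mu\|f\|^{2}$. On the other hand,
\eqref{change} gives
\begin{equation*}
\E X'(e)^{2}\leq4\sum_{a,s}\E\left[L_{e,a,s}\,;E_{e,a,s}\right]
\leq C\beta^{-4}\mu,
\end{equation*}
and so $\E\ip{X'}{f}^{2}\leq CR^{2}\beta^{-4}\mu\|f\|^{2}$. The
Cauchy--Schwarz inequality applied to \eqref{correlation} now yields
$\E\Phi^{2}\geq\mu(1-C/\beta)\|f\|^{2}$. Together with \eqref{mu}, this proves
\eqref{lower}. \qed

\medskip
The corollaries use the following results of Regev and Stephens-Davidowitz
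\cite[Sections 3 and 4]{rs}; see also \cite{ahps}. For a centered discrete
Gaussian on a lattice, the Hessian of the logarithm of the Laplace transform
is at every point at least its value at the origin. Moreover, the variance of
a linear functional does not increase when the lattice is replaced by a
sublattice, or when the quadratic form in the exponent is increased.

\medskip
\noindent
\textit{\textbf{Proof of Corollary \ref{cor-height}}}. Take $\phi=Gg$ in
\eqref{upper} and \eqref{lower}, and substitute in \eqref{duality}. This gives
\eqref{height}. The first result quoted above implies
$\log\E e^{\ip{h}{g}}\geq\frac12\E\ip{h}{g}^{2}$. Then \eqref{duality} and
\eqref{upper} give \eqref{laplace}. \qed

\medskip
\noindent
\textit{\textbf{Proof of Corollary \ref{cor-free}}}. Embed $\Omega$ and a
neighborhood of $\supp\phi$ in a large torus. The neutral configurations on
$\Omega$ form a sublattice of $\Lambda$. By Thomson's principle, their energy
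in $\Omega$ is at least their energy in $\T$. The monotonicity quoted above
reduces the claim to Theorem \ref{thm-upper}. \qed

\section{Related work of Fr\"ohlich--Spencer and of Garban--Sep\'ulveda}
\label{sec-related}

Fr\"ohlich and Spencer \cite{fs} write the gas as a convex combination of
gases of neutral multipoles, whose activities are reduced by complex
translations. A detailed account is given by Kharash and Peled \cite{kp}.
Their grouping of charges by scales, and their use of the logarithmic cost of
an isolated charge, have counterparts in Proposition \ref{prop-scales}. The
difference is that no expansion of the measure is made here. Apart from
\eqref{identity}, the only property of $q$ used for the upper bound is
\eqref{subgauss}. The smallest scale is treated separately, and this is what
allows the constant to be kept. The hierarchical removal of sparse errors is
also a standard idea in the theory of error correction; see G\'acs
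\cite{gacs} and Bravyi and Haah \cite{bh}.

Garban and Sep\'ulveda \cite{gs-vortex} derive their lower bound from a local
sampling procedure for the gas. Their argument is not perturbative, and it
gives information at temperatures not covered here. For large $\beta$, Theorem
\ref{thm-lower} replaces their factor $e^{o(\beta)}$ by the optimal constant.
In \cite{gs-reconstruction}, the same authors relate the Kosterlitz--Thouless
transition to the recovery of a free field from its fractional part. Garban
and Spencer \cite{garban-spencer} use Bayesian estimation to prove long-range
order in higher dimensions. Theorem \ref{thm-identity} belongs to this circle
of ideas. The feature needed here is that it is an equality, so that nothing
is lost in passing to the estimation problem.

Other proofs of delocalization and of the transition are due to Lammers
\cite{lammers}, to van Engelenburg and Lis \cite{el}, and to Aizenman, Harel,
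Peled and Shapiro \cite{ahps}. The renormalization group analysis in
\cite{bpr} gives the scaling limit, with
$\beta_{\rm eff}=\beta+O(e^{-c\beta})$. A scaling limit throughout the rough
phase is the subject of the recent preprint \cite{openai}. The theorems above
concern the value of the covariance. They neither use nor prove the existence
of a scaling limit.

\section{Further directions}
\label{sec-future}

The error $\beta^{-1/2}$ in \eqref{upper} comes from the hard decision made in
\eqref{decoder}, and is not expected to be the true one. After the dipoles,
the cheapest configurations consist of opposite charges at the ends of a
diagonal of a unit square, with energy $2/\pi$. This suggests that the next
term in the covariance has order $e^{-4\pi\beta}$. To reach it, the rule
\eqref{decoder} should be replaced by a local conditional expectation.

The two-point function of the Villain model involves a test function with a
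branch cut, and it is not covered by Theorem \ref{thm-upper}. It would be of
interest to adapt the decoding rule to this setting, and to obtain directly
the expansion
\begin{equation*}
\frac{1}{2\pi\beta}+\left(4\pi+o(1)\right)e^{-\pi^{2}\beta}
\end{equation*}
for its exponent of decay.

\end{document}
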